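\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Ec}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline\partial}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
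\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\title[The nonlinear Fourier transform in the plane]{Sharp bounds and the semiclassical limit for the nonlinear Fourier transform in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Riemann--Lebesgue inequality, with the linear constant, for the two-dimensional nonlinear Fourier transform. We also prove a Hausdorff--Young inequality above a level fixed by the $L^p$ norm, with constants independent of the mass. We then show that every $L^2$ solution of the defocusing Davey--Stewartson~II equation is given at each time by a single application of the transform. As a consequence,
\[
 \norm{u(t)}_{L^\infty}\le\frac1{4\pi|t|}\norm{u_0}_{L^1}
\]
for data of any size, exactly as for the free equation. Finally, we determine the semiclassical limit of the mass density, for all times, in terms of a convex variational problem. The proofs rest on the logarithm of the scattering solutions.
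\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{About the problem}
Suragan \cite{Sur} recently proved that the one-dimensional $\mathrm{SU}(1,1)$ Fourier transform satisfies the Hausdorff--Young inequality with constant one, which settled a problem of Muscalu, Tao and Thiele \cite{MTT}. Thus on the line the nonlinear transform obeys the linear bounds however large the potential is. This paper concerns large potentials in the plane.

We identify $\R^2$ with $\C$, write $z=x+iy$, and denote Lebesgue measure by $\dd z$. Put
\[
 e_k(z)=\e^{i(kz+\overline k\overline z)},\qquad
 \Cc f(z)=\frac1\pi\int\frac{f(w)}{z-w}\dd w,\qquad \Bc=\partial\,\Cc .
\]
For a bounded, compactly supported potential $q$ and $k\in\C$, let
\begin{equation}\label{eq:m}
 \db m_\pm=\pm e_{-k}\,q\,\overline{m_\pm},\qquad m_\pm(z)\to1\quad(z\to\infty).
\end{equation}
The nonlinear Fourier transform of $q$ and its linearization are
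\begin{equation}\label{eq:S}
 \Sc q(k)=\frac1{2\pi i}\int e_k\,\overline q\,(m_++m_-)\dd z,
 \qquad
 \Fc q(k)=\frac1{\pi i}\int e_k\,\overline q\dd z .
\end{equation}
This is the normalization of \cite{NRT}. The transform is a basic tool in the planar Calder\'on problem \cite{BU,AP}. It also integrates the defocusing Davey--Stewartson~II equation
\begin{equation}\label{eq:DS}
 i\partial_tu+\Box u=8u\Rea\Bc(|u|^2),\qquad u(0)=u_0,
 \qquad \Box:=\partial_x^2-\partial_y^2,
\end{equation}
a mass-critical cubic Schr\"odinger equation; see \cite{FA,BC,Sung}.

After work of Brown \cite{Brown} on small data and of Perry \cite{Perry} on weighted spaces, Nachman, Regev and Tataru \cite{NRT} proved the Plancherel theorem for $\Sc$ on all of $L^2$, together with global well-posedness and scattering for \eqref{eq:DS}. Their pointwise bound, recalled in Proposition \ref{prop:known}, gives
\begin{equation}\label{eq:known}
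 \norm{\Sc q}_{L^{p'}}\le C(\norm q_{L^2})\norm q_{L^p},\qquad 1\le p\le2 .
\end{equation}
The constant comes from a compactness argument and depends on the mass. The decay estimates of Fan, Killip, Vi\c san and Zhao \cite{FKVZ} for the usual mass-critical Schr\"odinger equation have the same kind of dependence.

Large mass is also the regime of the semiclassical limit, in which $q=\eps^{-1}A\e^{i\Theta/\eps}$. In one dimension this limit is described by the theory of Lax and Levermore \cite{LL}; see \cite{JLM} for the cubic Schr\"odinger equation. In the plane, Assainova, Klein, McLaughlin and Miller \cite{AKMM} derived an eikonal equation and conjectured WKB asymptotics for \eqref{eq:m} at sufficiently large rescaled $k$. To our knowledge, the limit has not been determined for all $k$, nor for \eqref{eq:DS} at all times.

\subsection{Main results}
Our first theorem removes the mass from \eqref{eq:known}, completely at $p=1$ and at high levels for $1<p<2$.

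\begin{theorem}\label{thm:bounds}
Let $q\in L^2(\C)$.

\textup{(a)} If $q\in L^1$, then almost everywhere
\begin{equation}\label{eq:RL}
 |\Sc q|+\big|\Cc(|\Sc q|^2)\big|\le\frac1\pi\norm q_{L^1}.
\end{equation}
Moreover, for every disc $D_R$ of radius $R$,
\begin{equation}\label{eq:growth}
 \norm{\Sc q}_{L^\infty}\le\frac1\pi\norm q_{L^1},\qquad
 \int_{D_R}|\Sc q|^2\dd k\le R\norm q_{L^1}.
\end{equation}
Both constants in \eqref{eq:growth} are optimal.

\textup{(b)} If $q\in L^p$ with $1<p<2$, then
\begin{equation}\label{eq:HY}
 \Big\|\Big(|\Sc q|-C_p\norm q_{L^p}^{p/(2-p)}\Big)_+\Big\|_{L^{p'}}\le C\norm q_{L^p},
\end{equation}
where $C$ is absolute and $C_p$ depends only on $p$.
\end{theorem}

The second inequality in \eqref{eq:growth} is false for $\Fc$, by homogeneity. We do not prove \eqref{eq:HY} without the subtracted level. That statement, the full planar analogue of the theorem in \cite{Sur}, is left open.

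The next theorem solves \eqref{eq:DS} with one transform in place of a direct and an inverse one. Write $E_t(z)=\e^{i\Rea(z^2)/4t}$.

\begin{theorem}\label{thm:formula}
For every $u_0\in L^2(\C)$ and $t\ne0$, the solution of \eqref{eq:DS} is
\begin{equation}\label{eq:formula}
 u(t,z)=\frac{E_t(z)}{4i|t|}\;\overline{\Sc(E_tu_0)\Big(\frac z{4t}\Big)} .
\end{equation}
\end{theorem}

With $\Fc$ in place of $\Sc$, this is the Fresnel formula for the free evolution. Hence the two theorems give the free dispersive inequality, including its constant.

\begin{corollary}\label{cor:decay}
Let $u$ solve \eqref{eq:DS} with $u_0\in L^2$, and let $t\neq0$. If $u_0\in L^1$, then
\begin{equation}\label{eq:decay}
 \norm{u(t)}_{L^\infty}\le\frac{\norm{u_0}_{L^1}}{4\pi|t|},
 \qquad
 \int_{D_R}|u(t)|^2\dd z\le\frac{R\norm{u_0}_{L^1}}{4|t|},
\end{equation}
and both constants are optimal. If $u_0\in L^p$ with $1<p<2$, then
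\begin{equation}\label{eq:decay-p}
 \Big\|\Big(|u(t)|-C_p|t|^{-1}\norm{u_0}_{L^p}^{p/(2-p)}\Big)_+\Big\|_{L^{p'}}
 \le C|t|^{1-2/p}\norm{u_0}_{L^p}.
\end{equation}
\end{corollary}

We turn to the semiclassical limit. Let $A\ge0$ be bounded, measurable and compactly supported, and let $\Theta$ be real and locally Lipschitz. We identify vectors with complex numbers, so that $\nabla f=2\db f$ for real $f$. For a locally bounded vector field $V$ put
\begin{equation}\label{eq:I}
 \Ic(V)=\inf_{\phi}\int\Big\{\frac12|\nabla\phi|^2
 +\int_0^{|\nabla\phi+V|}\big(\sqrt{r^2+4A^2}-r\big)\dd r\Big\}\dd w ,
\end{equation}
the infimum being over real $\phi$ with $\nabla\phi\in L^2(\C)$. The integrand is a strictly convex function of $\nabla\phi$.

\begin{theorem}\label{thm:semi}
As $\eps\downarrow0$, the following limits hold in the sense of distributions.

\textup{(a)} For $q^\eps=\eps^{-1}A\e^{i\Theta/\eps}$,
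\begin{equation}\label{eq:semi-S}
 \Big|\Sc q^\eps\Big(\frac\kappa\eps\Big)\Big|^2\longrightarrow
 \frac1{4\pi}\,\Delta_\kappa\,\Ic\Big(\overline\kappa-\frac12\nabla\Theta\Big).
\end{equation}

\textup{(b)} Let $U^\eps$ solve
\[
 i\eps\,\partial_tU+\eps^2\Box U=8U\Rea\Bc(|U|^2),\qquad U(0)=A\e^{i\Theta/\eps}.
\]
Then for every $t\ne0$,
\begin{equation}\label{eq:semi-U}
 |U^\eps(t,z)|^2\longrightarrow\frac1{4\pi}\,\Delta_z\,\Ic(V_{t,z}),
 \qquad
 V_{t,z}(w):=\frac{\overline z-\overline w}{4t}-\frac12\nabla\Theta(w).
\end{equation}
\end{theorem}

There is no restriction on the time, and the amplitude may be discontinuous. For example, if $A=\mathbf 1_\D$ and $\Theta=0$, the limit in \eqref{eq:semi-S} is $\mathbf 1_\D$.

\subsection{About the proof}
In \cite{Sur} the logarithm turns the nonlinear transform into a superposition of unit vectors which depend on a frozen background. We look for the same structure in the plane. The solutions of \eqref{eq:m} have no zeros, and their logarithms $\chi$ satisfy
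\[
 |\db\chi|=|q| .
\]
The transform can be read off from $\int\db\chi$, and Theorem \ref{thm:bounds} follows. The absence of zeros is the classical similarity principle of Bers and Vekua \cite{Vekua}, which is used throughout the theory \cite{BU,AP}. The closest earlier bound known to us is that of Astala and P\"aiv\"arinta \cite{AP}: their transform is bounded by one for conductivities that are constant outside the unit disc.

Theorem \ref{thm:formula} is obtained by applying the pseudo-conformal symmetry, used for Davey--Stewartson systems by Ozawa \cite{Ozawa}, to the scattering theorem of \cite{NRT}. Quadratic phases entered $\db$-problems with Bukhgeim \cite{Bukhgeim}. An approximate relation between his solutions and the free evolution $\e^{it\Box}$ appears in \cite{AFR}.

In the semiclassical regime, the equation for $\chi$ becomes an elliptic equation whose flux oscillates with the unknown itself. We identify its weak limit by compensated compactness \cite{Tartar}. The idea of deriving a zero-dispersion limit from an explicit formula is G\'erard's \cite{Gerard}, for the Benjamin--Ono equation.

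\medskip

Section \ref{sec:prelim} collects the quoted results and studies the logarithm. Theorems \ref{thm:bounds}, \ref{thm:formula} and \ref{thm:semi} are proved in Sections \ref{sec:bounds}, \ref{sec:formula} and \ref{sec:semi}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The $L^2$ theory}
We use the following results of Nachman, Regev and Tataru \cite{NRT}. Here $M$ is the Hardy--Littlewood maximal operator.

\begin{proposition}\label{prop:known}
\textup{(i)} The map $\Sc$ extends continuously to $L^2(\C)$, with $\Sc\circ\Sc=\mathrm{id}$ and $\norm{\Sc q}_{L^2}=\norm q_{L^2}$.

\textup{(ii)} One has $|\Sc q|\le C(\norm q_{L^2})\,M(\Fc q)$ almost everywhere, where $C(\cdot)$ is bounded on bounded sets.

\textup{(iii)} For $u_0\in L^2$, equation \eqref{eq:DS} has a unique solution in $C(\R;L^2)\cap L^4(\R\times\C)$. It satisfies
\[
 u(t)=\Sc\big(\e^{4it\Rea k^2}\Sc u_0\big),\qquad
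 \lim_{t\to\pm\infty}\big\|u(t)-\Fc\big(\e^{4it\Rea k^2}\Sc u_0\big)\big\|_{L^2}=0 .
\]
\end{proposition}

We also use standard properties of the Cauchy transform. One has $\db\,\Cc f=f$, and $\Bc$ is bounded on $L^r$ for $1<r<\infty$. For a compact set $K$, the operator $\Cc$ is compact from $L^\infty(K)$ to $C_0(\C)$. Finally, the Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{eq:HLS}
 \norm{\Cc f}_{L^{r^*}}\le H_r\norm f_{L^r},\qquad \frac1{r^*}=\frac1r-\frac12,\quad 1<r<2 .
\end{equation}

\subsection{The logarithm}
In this subsection $q$ is bounded and compactly supported. Set
\[
 \mu=\tfrac12(m_++m_-),\qquad \nu=\tfrac12(m_+-m_-),\qquad s=\Sc q .
\]
Then
\begin{equation}\label{eq:system}
 \db\mu=e_{-k}q\,\overline\nu,\qquad \db\nu=e_{-k}q\,\overline\mu .
\end{equation}
Both functions are holomorphic outside $\supp q$. By \eqref{eq:S}, as $z\to\infty$,
\begin{equation}\label{eq:expansion}
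 \mu=1+\frac{c(k)}z+O(z^{-2}),\qquad \nu=-\frac{i\,\overline{s(k)}}z+O(z^{-2}),
\end{equation}
which defines $c(k)$.

\begin{lemma}\label{lem:log}
For every $k\in\C$ and $|\omega|=1$ there is $\chi\in C_0(\C)$ such that $\mu+\overline\omega^2\nu=\e^\chi$ and
\begin{equation}\label{eq:chi}
 \db\chi=\overline\omega^2e_{-k}\,q\,\e^{-2i\Ima\chi},\qquad \chi=\Cc\db\chi .
\end{equation}
Moreover,
\begin{equation}\label{eq:residue}
 c(k)-i\,\overline\omega^2\,\overline{s(k)}=\frac1\pi\int\db\chi\dd z .
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ be any continuous solution of $\db m=e_{-k}q\overline m$ with a limit $m(\infty)$. Put $h=e_{-k}q\overline m/m$ where $m\ne0$, and $h=0$ elsewhere. Then $\db m=hm$, so $m\e^{-\Cc h}$ is entire and tends to $m(\infty)$. Liouville's theorem gives
\begin{equation}\label{eq:similarity}
 m=m(\infty)\,\e^{\Cc h}.
\end{equation}
In particular, a solution is determined by its limit. By the Fredholm alternative for the real-linear equation $m=m(\infty)+\Cc(e_{-k}q\overline m)$, the functions $m_\pm$ exist and depend smoothly on $k$.

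By \eqref{eq:system}, the function $m=\omega\mu+\overline\omega\nu$ is a solution with limit $\omega$. Taking $\chi=\Cc h$ in \eqref{eq:similarity} gives \eqref{eq:chi}. Comparing the coefficients of $1/z$ in $\e^\chi$ and in \eqref{eq:expansion} gives \eqref{eq:residue}.
\end{proof}

The next identity is a known consequence of the equation in the spectral variable. We include the short proof in order to fix the constants.

\begin{lemma}\label{lem:c}
We have $\db_kc=-i|s|^2$ and $c=-i\,\Cc(|s|^2)$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:system} in $k$ shows that the pair $(\db_k\mu,\ \partial_k\nu+iz\nu)$ again solves \eqref{eq:system}. By \eqref{eq:expansion}, its limit at infinity is $(0,\overline s)$. The pair $(s\nu,\overline s\mu)$ solves the same system and has the same limit. The uniqueness statement above, applied with the potentials $\pm q$ to the sum and the difference of the components, yields $\db_k\mu=s\nu$. The coefficient of $1/z$ in this identity is $\db_kc=-i|s|^2$.

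By \eqref{eq:chi}, the functions $\chi$ lie in a compact subset of $C_0(\C)$ independent of $k$. Hence $\int\db\chi\to0$ as $k\to\infty$, by the classical Riemann--Lebesgue lemma. Using \eqref{eq:residue} with $\omega=1$ and $\omega=i$, we see that $c$ and $s$ are bounded and vanish at infinity. Since $|s|^2\in L^1\cap L^\infty$, the entire function $c+i\,\Cc(|s|^2)$ vanishes at infinity, and is therefore zero.
\end{proof}

\section{Proof of Theorem \ref{thm:bounds}}\label{sec:bounds}

It suffices to treat bounded potentials with compact support. Indeed, the truncations $q_n=q\mathbf 1_{\{|q|\le n,\ |z|\le n\}}$ have smaller $L^p$ norms, and $\Sc q_n\to\Sc q$ in $L^2$. Hence $\Cc(|\Sc q_n|^2)\to\Cc(|\Sc q|^2)$ in $L^1_{\mathrm{loc}}$. Along a subsequence both convergences hold almost everywhere, and all the inequalities pass to the limit.

\begin{proof}[Proof of part \textup{(a)}]
By \eqref{eq:chi} we have $|\db\chi|=|q|$. Thus \eqref{eq:residue} gives
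\[
 \big|c(k)-i\,\overline\omega^2\,\overline{s(k)}\big|\le\frac1\pi\norm q_{L^1},\qquad|\omega|=1 .
\]
The maximum of the left side over $\omega$ is $|c|+|s|$. Lemma \ref{lem:c} now yields \eqref{eq:RL}. By Stokes' theorem,
\[
 \int_{D_R}|s|^2\dd k=i\int_{D_R}\db c\dd k\le\frac12\cdot2\pi R\,\norm c_{L^\infty}\le R\norm q_{L^1}.
\]

If $q\ge0$, then $\Sc(\delta q)(0)/\delta\to(\pi i)^{-1}\norm q_{L^1}$ as $\delta\downarrow0$. Since $\Sc(\delta q)$ is continuous, the first constant in \eqref{eq:growth} is optimal. The second constant is treated in Subsection \ref{sub:disc}.
\end{proof}

\begin{proof}[Proof of part \textup{(b)}]
The transform of $\lambda q(\lambda\,\cdot)$ is $\lambda^{-1}\Sc q(\cdot/\lambda)$, and \eqref{eq:HY} is invariant under this scaling. We may therefore assume $\norm q_{L^p}=1$.

Choose $r\in(1,p]$ so close to $1$ that the exponent $\varrho$ conjugate to $r^*$ lies in $[p,2)$. Then choose $a\in(0,1]$, depending only on $p$, with $4H_ra^{1-p/2}\le1$. Split
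\[
 q=q_1+q_2,\qquad q_2=q\,\mathbf 1_{\{|q|\le a\}} .
\]
These functions satisfy
\begin{equation}\label{eq:split}
 \norm{q_1}_{L^1}+\norm{q_1}_{L^r}\le C_p,\qquad
 \norm{q_2}_{L^2}\le a^{1-p/2},\qquad \norm{q_2}_{L^\varrho}\le1 .
\end{equation}

Fix $k$ and $\omega$. Let $\chi$ and $\chi_2$ be the logarithms associated with $q$ and $q_2$, and put $\psi=\chi-\chi_2$. By \eqref{eq:chi},
\begin{equation}\label{eq:difference}
 |\db\psi|\le|q_1|+2|q_2||\psi| .
\end{equation}
The function $\psi=\Cc\db\psi$ belongs to $L^{r^*}$. By \eqref{eq:HLS} and H\"older's inequality,
\[
 \norm\psi_{L^{r^*}}\le H_r\norm{q_1}_{L^r}+2H_r\norm{q_2}_{L^2}\norm\psi_{L^{r^*}}
 \le C_p+\tfrac12\norm\psi_{L^{r^*}} .
\]
Hence $\norm\psi_{L^{r^*}}\le C_p$. Integrating \eqref{eq:difference} gives
\[
 \int|\db\psi|\dd z\le\norm{q_1}_{L^1}+2\norm{q_2}_{L^\varrho}\norm\psi_{L^{r^*}}\le C_p .
\]
Apply \eqref{eq:residue} to both potentials, with $\omega=1$ and $\omega=i$. It follows that
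\[
 \norm{\Sc q-\Sc q_2}_{L^\infty}\le C_p .
\]

Finally, $\norm{q_2}_{L^2}\le1$. Proposition \ref{prop:known}(ii), the maximal theorem and the linear Hausdorff--Young inequality give $\norm{\Sc q_2}_{L^{p'}}\le C$. This constant is absolute because $p'\ge2$. The last two estimates prove \eqref{eq:HY}.
\end{proof}

\section{Proof of Theorem \ref{thm:formula}}\label{sec:formula}

The kernel of $\e^{it\Box}$ is $(4\pi|t|)^{-1}E_t(z-w)$. Since
\[
 E_t(z-w)=E_t(z)\,E_t(w)\,e_{-z/4t}(w),
\]
we have
\begin{equation}\label{eq:Fresnel}
 \e^{it\Box}u_0(z)=\frac{E_t(z)}{4i|t|}\;\overline{\Fc(E_tu_0)\Big(\frac z{4t}\Big)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
Let $v$ be the solution of \eqref{eq:DS} with initial value $\Sc u_0$. By parts (i) and (iii) of Proposition \ref{prop:known},
\begin{equation}\label{eq:v}
 v(\tau)=\Sc\big(\e^{4i\tau\Rea w^2}u_0\big),\qquad
 \lim_{\tau\to\pm\infty}\big\|v(\tau)-\Fc\big(\e^{4i\tau\Rea w^2}u_0\big)\big\|_{L^2}=0 .
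\end{equation}
For $\tau=1/(16t)$ the exponential here is $E_t(w)$. Thus the right side of \eqref{eq:formula} equals
\[
 \widetilde u=Gg,\qquad G(t,z)=\frac{E_t(z)}{4i|t|},\qquad
 g(t,z)=\overline{v\Big(\frac1{16t},\frac z{4t}\Big)} .
\]

We first check the equation for $t\neq0$. The function $G$ solves the free equation, with $G_x=(ix/2t)G$ and $G_y=-(iy/2t)G$. Therefore, in the sense of distributions,
\[
 (i\partial_t+\Box)\widetilde u
 =G\Big(ig_t+\Box g+\frac it(xg_x+yg_y)\Big)
 =\frac G{16t^2}\;\overline{(i\partial_\tau+\Box)v}\Big(\frac1{16t},\frac z{4t}\Big).
\]
We have $|\widetilde u|^2=|g|^2/(16t^2)$, and $\Bc$ commutes with the dilation $z\mapsto z/4t$. The equation for $v$ shows that the right side is $8\widetilde u\Rea\Bc(|\widetilde u|^2)$.

A change of variables gives $\norm{\widetilde u}_{L^4(\R\times\C)}=\norm v_{L^4(\R\times\C)}$. In particular, the nonlinear term belongs to $L^{4/3}(\R\times\C)$. By \eqref{eq:Fresnel} and the limit in \eqref{eq:v},
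\[
 \norm{\widetilde u(t)-\e^{it\Box}u_0}_{L^2}\longrightarrow0,\qquad t\to0 .
\]
Setting $\widetilde u(0)=u_0$, we obtain a function in $C(\R;L^2)\cap L^4(\R\times\C)$. Being continuous at $t=0$, it solves \eqref{eq:DS} on the whole time axis. Uniqueness in Proposition \ref{prop:known}(iii) gives $\widetilde u=u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:decay}]
For fixed $t$, the map $u_0\mapsto q=E_tu_0$ is a bijection which preserves all $L^p$ norms. By \eqref{eq:formula},
\[
 |u(t,z)|=\frac1{4|t|}\Big|\Sc q\Big(\frac z{4t}\Big)\Big| .
\]
Hence \eqref{eq:decay} is equivalent to \eqref{eq:growth}, including the optimality of the constants, and \eqref{eq:decay-p} follows from \eqref{eq:HY}.
\end{proof}

\section{Proof of Theorem \ref{thm:semi}}\label{sec:semi}

\subsection{The rescaled equation}
We write $\xi\cdot\xi'=\Rea(\xi\overline{\xi'})$ for the Euclidean scalar product. Fix $\kappa\in\C$. Let $\chi$ be given by Lemma \ref{lem:log} for $q^\eps$, $k=\kappa/\eps$ and $\omega=1$. Put
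\[
 X^\eps=\eps\chi,\qquad \phi^\eps=\Ima X^\eps,\qquad
 W^\eps=\phi^\eps+\Rea(\kappa z)-\tfrac12\Theta,\qquad \alpha^\eps=\frac{2W^\eps}\eps .
\]
Then $\nabla W^\eps=\nabla\phi^\eps+V$, where $V=\overline\kappa-\frac12\nabla\Theta$. Equation \eqref{eq:chi} becomes
\begin{equation}\label{eq:X}
 X^\eps=\Cc\big(\tfrac i2B^\eps\big),\qquad
 B^\eps=A\,\beta(\alpha^\eps),\qquad \beta(\alpha):=-2i\e^{-i\alpha}.
\end{equation}
Since $2\db X^\eps=\nabla\Rea X^\eps+i\nabla\phi^\eps$, we obtain
\begin{equation}\label{eq:J}
 J^\eps:=\nabla\phi^\eps-B^\eps=i\nabla\Rea X^\eps,\qquad \dv J^\eps=0 .
\end{equation}

Every sequence $\eps\downarrow0$ has a subsequence along which $B^\eps$ converges weak-$*$ in $L^\infty$, say to $B$. Define
\begin{equation}\label{eq:limits}
 X=\Cc\big(\tfrac i2B\big),\qquad \phi=\Ima X,\qquad P=\nabla\phi+V,\qquad J=\nabla\phi-B .
\end{equation}
Then $X^\eps\to X$ uniformly and $\nabla X^\eps\rightharpoonup\nabla X$ in $L^4$. In particular, $W^\eps$ converges locally uniformly to a function $W$ with $\nabla W=P$.

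\subsection{Identification of the weak limit}

\begin{lemma}\label{lem:law}
Almost everywhere,
\begin{equation}\label{eq:law}
 |B|\le2A,\qquad\text{and}\qquad
 P-B=\sqrt{|P|^2+4A^2}\;\frac P{|P|}\quad\text{if }P\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from $|B^\eps|=2A$. Passing to a further subsequence, let $\lambda_z$ be the Young measure of $\alpha^\eps$ modulo $2\pi$. Thus $\lambda_z$ is a probability measure on the circle, and $f(\alpha^\eps)\rightharpoonup\int f\dd\lambda_z$ for every continuous $2\pi$-periodic $f$. In particular,
\begin{equation}\label{eq:B-Young}
 B=A\int\beta\dd\lambda_z .
\end{equation}

Let $\av f$ denote the mean of $f$ over a period. The functions
\[
 h^\eps=\frac\eps2\int_0^{\alpha^\eps}f(\alpha)\dd\alpha
\]
converge locally uniformly to $\av fW$. They satisfy $\nabla h^\eps=f(\alpha^\eps)\nabla W^\eps$ and, by \eqref{eq:J}, $\nabla h^\eps\cdot J^\eps=\dv(h^\eps J^\eps)$. Therefore
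\begin{equation}\label{eq:divcurl}
 f(\alpha^\eps)\nabla W^\eps\rightharpoonup\av fP,\qquad
 f(\alpha^\eps)\nabla W^\eps\cdot J^\eps\rightharpoonup\av fP\cdot J .
\end{equation}
Both sequences are bounded in $L^2_{\mathrm{loc}}$, so the convergence is weak in that space. Now use $\nabla W^\eps=J^\eps+V+A\beta(\alpha^\eps)$, and apply \eqref{eq:divcurl} to $f$ and to the components of $f\beta$. With $F=J+V=P-B$, we obtain
\begin{equation}\label{eq:energy}
 f(\alpha^\eps)|\nabla W^\eps|^2\rightharpoonup\av{fD},\qquad
 D(\alpha):=P\cdot\big(F+A\beta(\alpha)\big).
\end{equation}

Let $f\ge0$ and $g$ be real, continuous and periodic, and let $\xi\in\C$. The weak limit of the nonnegative functions $f(\alpha^\eps)|\nabla W^\eps-g(\alpha^\eps)\xi|^2$ gives
\begin{equation}\label{eq:square}
 \av{fD}-2\av{fg}\,P\cdot\xi+|\xi|^2\int fg^2\dd\lambda_z\ge0 .
\end{equation}
By using a countable dense family of triples $(f,g,\xi)$, we see that for almost every $z$ this holds for all triples at once. Fix such a point at which $P\ne0$.

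Taking $g=0$ shows that $D\ge0$. Next take $\xi=P$ and $g=(D+\delta)/|P|^2$ with $\delta>0$, and replace $f$ by $f/g^2$. Then \eqref{eq:square} yields
\[
 \int f\dd\lambda_z\ge|P|^2\av{f\,\frac{D+2\delta}{(D+\delta)^2}}\ge|P|^2\av{\frac f{D+\delta}} .
\]
Put $n=P/|P|$ and $j=F\cdot n$, and let $\gamma$ be the angle between $\beta(\alpha)$ and $n$. Then $D=|P|(j+2A\cos\gamma)$. Letting $\delta\downarrow0$, we find
\[
 \lambda_z\ge\lambda^0:=\frac{|P|}{j+2A\cos\gamma}\,\frac{\mathrm d\alpha}{2\pi}.
\]
The density must be integrable, so $j>2A$. The total mass $\ell$ of $\lambda^0$ and its first moment are
\[
 \ell=\frac{|P|}{\sqrt{j^2-4A^2}}\le1,\qquad
 A\int\beta\dd\lambda^0=(|P|-j\ell)\,n .
\]
By \eqref{eq:B-Young},
\[
 F=P-B=j\ell\,n-A\int\beta\dd(\lambda_z-\lambda^0).
\]
The measure $\lambda_z-\lambda^0$ is nonnegative and has mass $1-\ell$. Taking the scalar product with $n$ gives $j(1-\ell)\le2A(1-\ell)$. Since $j>2A$, we conclude that $\ell=1$. Hence $F=jn$ and $j=\sqrt{|P|^2+4A^2}$, which is \eqref{eq:law}.
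\end{proof}

\subsection{The variational problem}
Write $\Ec(\kappa)=\Ic(\overline\kappa-\frac12\nabla\Theta)$.

\begin{lemma}\label{lem:variational}
Let $B\in L^\infty$, and define $\phi$ and $P$ by \eqref{eq:limits}. If \eqref{eq:law} holds, then $\phi$ is the minimizer in \eqref{eq:I}, unique up to a constant. Moreover,
\begin{equation}\label{eq:supergradient}
 \Ec(\kappa+h)\le\Ec(\kappa)-\Rea\Big(h\int B\dd z\Big)+C|h|^2,\qquad h\in\C,
\end{equation}
where $C$ depends only on $\supp A$.
\end{lemma}

\begin{proof}
As a function of $\xi=\nabla\phi$, the integrand in \eqref{eq:I} equals
\[
 \int_0^{|\xi+V|}\sqrt{r^2+4A^2}\dd r-\xi\cdot V-\tfrac12|V|^2 .
\]
This function is strictly convex. Condition \eqref{eq:law} says that $P-B-V=J$ is a subgradient at $\xi=\nabla\phi$. As in \eqref{eq:J}, we have $J=i\nabla\Rea X$, so $J$ is orthogonal in $L^2$ to all gradients. Integrating the subgradient inequality proves the first assertion.

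Fix a real $\zeta\in C_c^\infty(\C)$ equal to one near $\supp A$, and put $\eta=\zeta\Rea(hz)$. Then $\nabla\eta=\overline h$ on $\supp A$. Use $\phi-\eta$ as a competitor for $\Ec(\kappa+h)$. The inner integral in \eqref{eq:I} is unchanged, and hence
\[
 \Ec(\kappa+h)\le\Ec(\kappa)-\int\nabla\phi\cdot\nabla\eta\dd z+\frac12\int|\nabla\eta|^2\dd z .
\]
Since $\int\nabla\phi\cdot\nabla\eta=\int B\cdot\nabla\eta=\Rea(h\int B)$, this is \eqref{eq:supergradient}.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Completion of the proof of Theorem \ref{thm:semi}]
By Lemmas \ref{lem:law} and \ref{lem:variational}, inequality \eqref{eq:supergradient} holds at every $\kappa$, for every weak-$*$ limit point $B$ of $B^\eps$. Since $|\int B|\le2\norm A_{L^1}$, the function $\Ec$ is locally Lipschitz. At a point where it is differentiable, \eqref{eq:supergradient} forces $\int B=-2\partial\Ec(\kappa)$ for every limit point. Therefore
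\begin{equation}\label{eq:B-limit}
 \int B^\eps\dd z\longrightarrow-2\,\partial\Ec(\kappa)
\end{equation}
boundedly, for almost every $\kappa$.

Let $c$ be the coefficient in \eqref{eq:expansion} for $q^\eps$, and put
\[
 s^\eps(\kappa)=\Sc q^\eps(\kappa/\eps),\qquad c^\eps(\kappa)=\eps\,c(\kappa/\eps).
\]
Lemmas \ref{lem:log} and \ref{lem:c} give
\[
 c^\eps-i\eps\,\overline{s^\eps}=\frac i{2\pi}\int B^\eps\dd z,\qquad
 |s^\eps|^2=i\,\db c^\eps .
\]
By the Plancherel identity, $\norm{s^\eps}_{L^2}=\norm A_{L^2}$, so $\eps s^\eps\to0$ in $L^2$. Together with \eqref{eq:B-limit}, this shows that $c^\eps\to-(i/\pi)\,\partial\Ec$ in $L^1_{\mathrm{loc}}$. Hence
\[
 |s^\eps|^2\longrightarrow\frac1\pi\,\db\partial\Ec=\frac1{4\pi}\Delta\Ec
\]
in the sense of distributions. This proves part (a).

For part (b), note that $U^\eps(t,z)=\eps u(\eps t,z)$, where $u$ solves \eqref{eq:DS} with $u_0=q^\eps$. By Theorem \ref{thm:formula},
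\[
 |U^\eps(t,z)|^2=\frac1{16t^2}\Big|\Sc\big(\eps^{-1}A\e^{i\Theta_t/\eps}\big)\Big(\frac z{4t\eps}\Big)\Big|^2,
 \qquad \Theta_t(w)=\Theta(w)+\frac{\Rea w^2}{4t}.
\]
Apply part (a) to the phase $\Theta_t$, with $\kappa=z/4t$. Since $\overline\kappa-\frac12\nabla\Theta_t=V_{t,z}$ and $\Delta_\kappa=16t^2\Delta_z$, we obtain \eqref{eq:semi-U}.
\end{proof}

\subsection{The disc}\label{sub:disc}
Let $A=\mathbf 1_\D$ and $\Theta=0$. Take $B=B_0\mathbf 1_\D$ with a constant $B_0$. Since $\Cc\mathbf 1_\D=\overline z$ in $\D$, we have $P=\overline\kappa+B_0/2$ there. Condition \eqref{eq:law} holds with
\[
 B_0=-2\overline\kappa\quad(|\kappa|\le1),\qquad B_0=-2/\kappa\quad(|\kappa|>1).
\]
Indeed, in the first case $P=0$ and $|B_0|\le2$. In the second case $|P|=|\kappa|-|\kappa|^{-1}$ and $|P-B_0|=|\kappa|+|\kappa|^{-1}$.

By Lemma \ref{lem:variational}, $\partial\Ec=-\pi B_0/2$ almost everywhere. This function is continuous across the unit circle, so $\Delta\Ec=4\pi\mathbf 1_\D$. Thus the nonnegative functions $|s^\eps|^2$ converge to $\mathbf 1_\D$ in distributions, and hence against continuous functions of compact support. With $R=1/\eps$ it follows that
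\[
 \int_{|k|<R}|\Sc q^\eps|^2\dd k=\frac{\pi+o(1)}{\eps^2},\qquad
 R\norm{q^\eps}_{L^1}=\frac\pi{\eps^2}.
\]
So the second constant in \eqref{eq:growth} is optimal. This completes the proof of Theorem \ref{thm:bounds}.

\begin{remark}
Put $f=X+i\kappa z$. On the set $\{P\ne0\}$, condition \eqref{eq:law} gives
\[
 \db f\,(\partial f-i\,\partial\Theta)=A^2 .
\]
Up to normalization, this is the eikonal equation of \cite{AKMM}. The variational problem continues it to all $\kappa$ by allowing a region where $P=0$. We have determined only the leading order of the phase $\Ima\chi$, and not the WKB amplitude conjectured in \cite{AKMM}.
\end{remark}

\begin{remark}
Lemma \ref{lem:log} shows that $\mu+\overline\omega^2\nu$ never vanishes, so $|\nu|<|\mu|$ by continuity from infinity. Taking the coefficient of $\overline\omega^2$ in \eqref{eq:residue} gives
\[
 \Sc q(k)=\frac1{\pi i}\int e_k\,\overline q\;\frac{|\mu|^2-|\nu|^2}{\overline\mu^{\,2}}\dd z .
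\]
The last factor has modulus at most one, so this is a planar counterpart of the frozen synthesis operator of \cite{Sur}. We have no substitute for the one-sided frequency argument that supplies the $L^2$ bound on the line. For this reason the inequality $\norm{\Sc q}_{L^{p'}}\le C\norm q_{L^p}$, with $C$ independent of the mass, remains open for $1<p<2$. By Theorem \ref{thm:formula}, it is equivalent to the corresponding $L^p$--$L^{p'}$ decay estimate for \eqref{eq:DS}.
\end{remark}

\end{document}
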